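\documentclass[12pt,a4paper]{article}
\usepackage[english]{babel}
\usepackage{amsfonts,amsmath,amsthm,amssymb}
\usepackage[footskip=.5in]{geometry}

\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{coro}[teo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[teo]{Definition}
\newtheorem{rem}[teo]{Remark}

\DeclareMathOperator\Ham{Ham}
\DeclareMathOperator\di{dist}
\DeclareMathOperator\osc{osc}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\T{\mathbb T}
\def\eps{\varepsilon}

\begin{document}

\title{\vspace*{-2cm}One-parameter groups of intermediate growth for Hofer's bi-invariant metric\footnote{2020 MSC Primary 53D22, 58B20; Secondary 22E65, 58D05, 11J13.}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\abstract{\footnotesize{\noindent We show that a one-parameter group of Hamiltonian diffeomorphisms of a closed symplectic manifold can be unbounded for Hofer's metric and still grow sublinearly. This answers a question of Polterovich. On the product of two tori of areas $1$ and $\sqrt2$, the flow of an explicit trigonometric polynomial moves away from the identity like $t^{1/3}$. More generally, every nondecreasing function $g\ge 1$ with $g(t)/t^\beta$ nonincreasing for some $\beta<1$ is, up to constant factors, the growth of a smooth autonomous flow. Sublinear growth can be arbitrarily close to linear, although not on a fixed manifold, and intermediate growth also occurs on K3 surfaces. The main tool is a two-sided formula for the Hofer distance on torus bundles over integral affine manifolds.}}

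\setlength{\parindent}{0cm}

\section{Introduction}

This paper is about the long time behaviour of one-parameter groups $t\mapsto e^{tH}$ in the group $\Ham(M,\omega)$ of Hamiltonian diffeomorphisms of a closed symplectic manifold, equipped with Hofer's bi-invariant Finsler metric. As far as we know, in every example understood until now the function
$$
\ell_H(t)=\di(1,e^{tH})
$$
is either bounded or grows linearly. Polterovich asked whether there are one-parameter groups of \textit{intermediate growth}, that is, with $\ell_H$ unbounded and $\ell_H(t)=o(t)$; see \cite[Question 1.1]{bfps}. We prove that there are. In the first part we compute the Hofer distance, up to universal constants, for a family of Hamiltonians on torus bundles (Theorem \ref{formula}). In the second part we use the same estimates to construct one-parameter groups of prescribed growth (Theorem \ref{prescribed}). The third part contains the examples.

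\medskip

Let us recall the context. In a locally exponential Lie group with a bi-invariant Finsler metric, one-parameter groups are short paths inside any ball of the norm on which the exponential map is a diffeomorphism, and the exponential map never increases distances. This was proved by Larotonda \cite[Section 4.1]{lar}, who also raised the problem of what happens beyond such a ball, and pointed to Hofer's metric as the example that the theory should eventually reach \cite[Section 5.6.1]{lar}. For that metric, one-parameter groups are again short for small times \cite{bp,mcduff}. For large times, the following was known.
\begin{itemize}
\item[-] A connected finite dimensional Lie group with a bi-invariant metric is the product of a compact group and a vector space \cite[Section 7]{milnor}. Its one-parameter groups are therefore bounded or grow linearly.
\item[-] In $\R^{2n}$, every compactly supported one-parameter group is bounded (Sikorav \cite{sikorav}). On closed symplectically aspherical manifolds, linear growth is generic \cite[Section 6.3]{pr}.
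\item[-] The dichotomy between bounded and linear growth holds on open surfaces of infinite area (Polterovich and Siburg \cite{ps}). It also holds on the two-sphere, by a recent theorem of Buhovsky, Feuerstein, Polterovich and Shelukhin \cite{bfps}, who expect it to hold on all surfaces.
\end{itemize}

The dichotomy fails in dimension four. Write $\T=\R/\Z$, and for $\alpha>0$ consider on $\T^4$ the form and the function
\begin{equation}\label{ejemplo}
\begin{split}
\omega_\alpha&=dq_1\wedge dp_1+\alpha\, dq_2\wedge dp_2,\\
H&=(2-\cos 2\pi q_1-\cos 2\pi q_2)\,\sin 2\pi(p_1+p_2).
\end{split}
\end{equation}
Our results are the following. The symbol $\asymp$ means that the ratio of the two sides stays between two positive constants; for functions of $t$ this refers to $t\ge1$.
\begin{itemize}
\item[-] The group generated by (\ref{ejemplo}) grows linearly if $\alpha$ is rational, and has intermediate growth if $\alpha$ is irrational. For $\alpha=\sqrt2$ we have $\ell_H(t)\asymp t^{1/3}$ (Theorem \ref{toro}).
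\item[-] For each $\beta<1$ there is a closed symplectic manifold on which every nondecreasing function $g\ge1$, with $g(t)/t^\beta$ nonincreasing, satisfies $g\asymp\ell_H$ for some smooth $H$ (Theorem \ref{todas}). Thus $\sqrt t$, all the other powers $t^a$ with $0<a<1$, and rates as slow as $\log\log t$ occur.
\item[-] Every sublinear function is eventually exceeded by a sublinear $\ell_H$ on some six-dimensional torus (Theorem \ref{casilineal}). The manifold must depend on the function (Proposition \ref{gap}).
\item[-] Intermediate growth occurs on every torus with an irrational linear symplectic form, on certain K3 surfaces, and on the products of these with any closed symplectic manifold (Corollary \ref{k3}).
\end{itemize}

The mechanism can be seen in (\ref{ejemplo}). Write $H=f(q)\sin 2\pi y$ with $y=p_1+p_2$. The translation $y\mapsto y+1/2$ changes the sign of $H$. If it were Hamiltonian, the flow of $H$ would consist of commutators with a fixed element, and would be bounded. It is not Hamiltonian, but it can be realized by a Hamiltonian diffeomorphism over the set $\{f\ge\eps\}$. The cost of doing so is the longest time $\tau(\eps)$ that the line of slope $1/\alpha$ can spend in that set. Discarding the rest of $H$ costs about $t\eps$. A comparison with functions that have no fast contractible orbits shows that this strategy is optimal up to a constant, so that
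$$
\ell_H(t)\asymp\sup_{\eps>0}\,\min\{t\eps,\tau(\eps)\}.
$$

Several ingredients are not new. The boundedness of reversible flows is recalled in \cite{bfps}, and the use of commutators to bound Hofer's metric goes back to Sikorav \cite{sikorav}. The comparison with slow functions through an action selector is the method of Frauenfelder, Ginzburg and Schlenk \cite{fgs}. Irrational symplectic tori were used by Zehnder \cite{zehnder} to produce hypersurfaces without closed characteristics, and Usher \cite{usher2} found such hypersurfaces in K3 surfaces and many other manifolds. The use of a nearly degenerate linear form to create room, in Section \ref{general}, is in the spirit of a lemma of Polterovich presented in \cite{guth}.

\medskip

The paper is arranged as follows. Section \ref{metric} fixes the notation and states the facts from Floer theory that we need. In Section \ref{affine} we introduce the torus bundles and prove the upper and lower bounds; the main result there is Theorem \ref{formula}. Section \ref{growth} is devoted to Theorem \ref{prescribed}. The results listed above are derived in Section \ref{examples}.

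\section{Hofer's metric and one-parameter groups}\label{metric}

Throughout, $(M,\omega)$ is a closed connected symplectic manifold. The Hamiltonian field of $H$ is defined by $\omega(X_H,\cdot)=dH$, and $\{F,G\}=dF(X_G)$. For $\omega=\sum dq_i\wedge dp_i$ this gives $\dot q=\partial_pH$, $\dot p=-\partial_qH$. The flow of $H\in C^\infty(M)$ is denoted by $e^{tH}$. If $\psi$ is a symplectomorphism, then $\psi^{-1}e^{H}\psi=e^{H\circ\psi}$.

\subsection{The bi-invariant distance}

\begin{defi}[Hofer's metric]
Let $\osc H=\max H-\min H$. The length of a path in $\Ham(M,\omega)$ generated by $(H_t)_{t\in[0,1]}$ is $\int_0^1\osc H_t\,dt$, and $\di(\phi,\psi)$ is the infimum of the lengths of the paths joining $\phi$ and $\psi$. This is a bi-invariant distance \cite{hofer,lm,polbook}. The function $\ell_H(t)=\di(1,e^{tH})$ is subadditive, so the \textit{slope}
$$
\rho(H)=\lim_{t\to+\infty}\ell_H(t)/t
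$$
exists. The group $e^{tH}$ has \textit{intermediate growth} if $\rho(H)=0$ and $\ell_H$ is unbounded.
\end{defi}

All our upper bounds come from the next lemma. Its first item is the exponential metric decreasing property of \cite[Section 4.1.1]{lar}.

\begin{lem}\label{basic}
Let $H,K\in C^\infty(M)$ and $\phi,\psi\in\Ham(M,\omega)$. Then
\begin{enumerate}
\item $\di(e^H,e^K)\le\osc(H-K)$.
\item $\di(1,\phi\psi\phi^{-1}\psi^{-1})\le 2\di(1,\psi)$.
\item If $H\circ\psi=-H$, then $\ell_H(t)\le2\di(1,\psi)$ for all $t$.
\end{enumerate}
\end{lem}
\begin{proof}
The path $e^{-tK}e^{tH}$ is generated by $(H-K)\circ e^{tK}$, which proves the first item. The second follows from the triangle inequality and the invariance of the distance under conjugation and inversion. For the third, note that $e^{tH}=e^{tH/2}\psi^{-1}e^{-tH/2}\psi$.
\end{proof}

On a fixed manifold, sublinear growth cannot come arbitrarily close to linear growth.

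\begin{prop}[A gap below linear growth]\label{gap}
For each $(M,\omega)$ there is a function $g_M(t)=o(t)$ such that $\ell_H=O(g_M)$ for every $H\in C^\infty(M)$ with $\rho(H)=0$.
\end{prop}
\begin{proof}
Fix a Riemannian metric, and let $\mathcal B$ be the set of smooth $1$-Lipschitz functions of zero mean. It is totally bounded for the uniform norm. By Lemma \ref{basic}.1 the maps $H\mapsto\ell_H(t)/t$, $t>0$, are $2$-Lipschitz for that norm. Hence they converge to $\rho$ uniformly on $\mathcal B$, and
$$
\eta(t)=\sup_{s\ge t}\ \sup_{H\in\mathcal B}\,|\ell_H(s)/s-\rho(H)|
$$
decreases to $0$. If $\rho(H)=0$, we can assume that $H/L\in\mathcal B$ for some $L\ge1$. Then $\ell_H(t)=\ell_{H/L}(Lt)\le L\,t\,\eta(t)$, and we take $g_M(t)=t\eta(t)$.
\end{proof}

\subsection{Slow functions}

\begin{rem}[The action selector]\label{selector}
Assume that $\pi_2(M)=0$. We will use the spectral invariant of the fundamental class constructed by Schwarz \cite{schwarz} (see also \cite{fgs}), and only for autonomous Hamiltonians. With the usual choice of signs, it is a map $c:C^\infty(M)\to\R$ with the following properties.
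\begin{enumerate}
\item $\min(H-K)\le c(H)-c(K)\le\max(H-K)$.
\item If all the contractible $1$-periodic orbits of $H$ are constant, then $c(H)$ is a critical value of $H$.
\item If $H$ is a Morse function, then $c(\lambda H)=\lambda\max H$ for all small $\lambda>0$.
\item $c(H)+c(-H)\le\di(1,e^H)$.
\end{enumerate}
\end{rem}

\begin{defi}
A function $K\in C^\infty(M)$ is \textit{slow} if, for every $0<\lambda\le1$, each trajectory $s\mapsto e^{sK}(x)$, $0\le s\le\lambda$, that is closed and contractible is constant.
\end{defi}

The following is well known. We include the short proof.

\begin{lem}\label{slow}
Assume that $\pi_2(M)=0$. If $K$ is slow, then $c(K)=\max K$.
\end{lem}
\begin{proof}
The function $\lambda\mapsto c(\lambda K)/\lambda$ is continuous on $(0,1]$, and its values are critical values of $K$. By Sard's theorem it is constant. Approximating $K$ uniformly by Morse functions, and using the first and third properties of $c$, we see that its limit as $\lambda\to0^+$ is $\max K$.
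\end{proof}

\section{Torus bundles over affine manifolds}\label{affine}

\begin{defi}[Affine flows]\label{aflow}
Let $\Gamma\subset \mathrm{GL}_n(\Z)\ltimes\R^n$ be a group of affine maps acting freely, properly discontinuously and cocompactly on $\R^n$. Assume that the linear parts of its elements fix a nonzero vector $v\in\Z^n$. The translations $q\mapsto q+sv$ descend to a flow on the closed manifold $N=\R^n/\Gamma$, whose generator we denote by $V$. We call $(N,V)$ an \textit{affine flow}. A \textit{segment of duration $T$} is a set of the form $\{q+sv:0\le s\le T\}\subset N$. It need not be embedded.
\end{defi}

\begin{defi}[The associated symplectic manifold]
Let $\Gamma$ act on $\R^n\times\T^n$ by $(q,p)\mapsto(Aq+b,(A^{t})^{-1}p)$, where $A$ and $b$ are the linear and translation parts. We put
$$
M=(\R^n\times\T^n)/\Gamma,\qquad \omega=\sum dq_i\wedge dp_i .
$$
This is a closed symplectic manifold with universal cover $\R^{2n}$, so $\pi_2(M)=0$. It carries the projection $q:M\to N$ and, since $Av=v$, the function
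$$
y=\langle p,v\rangle:M\to\T.
$$
\end{defi}

In this section and the next one, $M$ is this manifold. For a Hamiltonian of the form $H(q,y)$ the equations of motion are
\begin{equation}\label{motion}
\dot q=(\partial_yH)\,v,\qquad \dot p=-\partial_qH,\qquad\textrm{hence}\qquad \dot y=-VH.
\end{equation}

\begin{rem}\label{linear}
Every nonzero linear flow on a torus $\T^n$ is an affine flow. Indeed, if $w$ is its velocity, choose $L\in \mathrm{GL}_n(\R)$ with $Lw\in\Z^n$, and take $\Gamma=L\Z^n$, $v=Lw$. In this case $M$ is a torus with a linear symplectic form.
\end{rem}

\begin{defi}[Sojourn times]
Let $f:N\to[0,+\infty)$ be continuous and $\eps>0$. We denote by $\tau_f(\eps)\in[0,+\infty]$ the supremum of the durations of the segments contained in $\{f\ge\eps\}$, and we set $\tau_f(\eps)=0$ if this set is empty. We define
$$
\Psi(f)=\sup_{\eps>0}\,\min\{\eps,\tau_f(\eps)\}.
$$
Thus $\Psi(f)$ is the side of the largest square that fits under the graph of $f$ along an orbit.
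\end{defi}

\begin{rem}\label{psi}
By compactness, if $\tau_f(\eps)$ is finite and positive, then it is attained. If it is infinite, then $\{f\ge\eps\}$ contains a whole orbit. Since $\tau_f$ is nonincreasing, for all $t,\eps>0$ we have
\begin{equation}\label{minmax}
\min\{t\eps,\tau_f(\eps)\}\le\Psi(tf)\le\max\{t\eps,\tau_f(\eps)\}.
\end{equation}
In particular, if the flow is minimal and $f$ has a zero, then $\Psi(tf)=o(t)$.
\end{rem}

\subsection{Cheap translations}

The time-one map of a function $-S(q)$ fixes $q$ and adds $VS(q)$ to $y$. The equation $VS=1$ has no solution on the closed manifold $N$. The next lemma solves it on sets of finite sojourn time, by a smoothed version of the time elapsed since the last visit to the complement.

\begin{lem}\label{clock}
Let $T>0$, and let $Z\subset N$ be a closed set that contains no segment of duration $T$. Then there exists $S\in C^\infty(N)$ with $0\le S\le T$ and $VS=1$ on $Z$.
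\end{lem}
\begin{proof}
Let $W\ge0$ be a smooth function on $N$ whose zero set is $Z$, and put
$$
G(q,s)=\int_0^sW(q-rv)\,dr.
$$
By hypothesis $G(\cdot,T)>0$. Multiplying $W$ by a constant, we can assume that $G(\cdot,T)\ge1$. Let $\chi:\R\to[0,1]$ be smooth, with $\chi(0)=1$ and $\chi=0$ on $[1,+\infty)$, and define
$$
S(q)=\int_0^T\chi(G(q,s))\,ds.
$$
Then $S$ is smooth and $0\le S\le T$. We have $VG(q,s)=W(q)-W(q-sv)=W(q)-\partial_sG(q,s)$. Therefore, if $q\in Z$,
$$
VS(q)=-\int_0^T\chi'(G)\,\partial_sG\,ds=\chi(0)-\chi(G(q,T))=1.\qedhere
$$
\end{proof}

\begin{rem}[Truncation]\label{trunc}
Given $f\in C^\infty(N)$ and $h,\eta>0$, there is a smooth function $\hat f$ that vanishes outside $\{|f|\ge h\}$ and satisfies $|f-\hat f|\le h+\eta$. It suffices to compose $f$ with a smooth function that is zero on $[-h,h]$ and lies within $h+\eta$ of the identity.
\end{rem}

\subsection{Lower bounds}

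We now show that the selector $c$ detects long segments. The comparison function is a bump that varies slowly along the segment, placed inside a slab with very steep walls. The steepness does no harm, because the trajectories in the walls are straight lines.

\begin{prop}\label{lower}
There is an absolute constant $\kappa_0>0$ with the following property. Let $J\subset\T$ be a closed arc of length $\delta\in(0,1)$, let $\Sigma\subset N$ be a segment of duration $T>0$, and let $a\ge0$, $b>0$. Assume that $H\in C^\infty(M)$ satisfies
\begin{enumerate}
\item $H\ge-a$ on $\{y\in J\}$,
\item $H\ge b$ on $\{y\in J,\ q\in\Sigma\}$,
\item $H\le0$ on some level set $\{y=y_0\}$.
\end{enumerate}
Then $\di(1,e^H)\ge\min\{b,\ \kappa_0\delta T-a\}$.
\end{prop}
\begin{proof}
Fix once and for all a smooth function $k\ge0$ on $\R$, supported in $[-1/4,1/4]$ and of integral $1$. Fix also a smooth function $U:\R\to[0,1]$, supported in $(-1/2,1/2)$, with $U(0)=1$. There is a constant $L_0$ such that, for every smooth $B:\R\to\R$ with $|B^{(i)}|\le\|k^{(i)}\|_{L^1}$ for $i=0,1,2$, the plane vector field
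\begin{equation}\label{field}
(\sigma,\xi)\mapsto\big(B(\sigma)U'(\xi),\,-B'(\sigma)U(\xi)\big)
\end{equation}
is $L_0$-Lipschitz. We put $\kappa_0=1/L_0$.

\smallskip

\textit{The comparison function.} Let $0<h<\min\{a+b,\kappa_0\delta T\}$. Let $O\subset N$ be the set of those $q$ such that $H+a>h$ at all the points over $q$ with $y\in J$. It is an open set containing $\Sigma$. Write $\Sigma=\{q_*+sv:|s|\le T/2\}$. The open set
$$
O'=\{q: q+sv\in O\textrm{ for all }|s|\le T/4\}
$$
contains $\Sigma'=\{q_*+sv:|s|\le T/4\}$. Choose a smooth $\zeta:N\to[0,1]$ supported in $O'$ and equal to $1$ on $\Sigma'$, and put
$$
\varphi(q)=\int_\R k(r)\,\zeta(q+Trv)\,dr.
$$
Then $0\le\varphi\le1$, $\varphi(q_*)=1$, and $\varphi$ vanishes outside $O$. Moreover, for any $q_0$, the function
$$
B(\sigma)=\varphi(q_0+T\sigma v)=\int_\R k(r-\sigma)\,\zeta(q_0+Trv)\,dr
$$
satisfies the bounds required for (\ref{field}).

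Let $y_*$ be the centre of $J$. Put $u(y)=U((y-y_*)/\delta)$ on $J$ and $u=0$ elsewhere. Let $W\ge0$ be a smooth function on $\T$ whose zero set is $J$. For $C>0$ we consider
$$
K=h\,\varphi(q)u(y)-C\,W(y),\qquad\textrm{for which }\max K=h.
$$
On $\{y\in J\}$ we have $K\le H+a$, by the first hypothesis and the choice of $O$. Given $\eta>0$, the inequality $H+a>-\eta$ holds on a neighbourhood of $\{y\in J\}$, and outside this neighbourhood $W$ is bounded below by a positive constant. Hence for large $C$ we have
\begin{equation}\label{compar}
K\le H+a+\eta\quad\textrm{ on }M.
\end{equation}

\textit{The function $K$ is slow.} A closed contractible trajectory of $K$, of period $\lambda\le1$, lifts to a closed trajectory $(q(t),p(t))$ in $\R^{2n}$. At a zero of $u$ we also have $u'=0$. So by (\ref{motion}), a trajectory that meets $\{u(y)=0\}$ is given by $\dot p=0$, $\dot q=-CW'(y)v$. This is a line with constant velocity, which is closed only if it is constant.

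Otherwise the trajectory stays in $\{u(y)>0\}$, where $W$ vanishes identically. By (\ref{motion}) we can write $q(t)=q(0)+T\sigma(t)v$ and $y(t)=y_*+\delta\xi(t)$, for a suitable lift of $y_*$. Then $x=(\sigma,\xi)$ is a closed trajectory of the field (\ref{field}) multiplied by $h/(\delta T)$. This field has Lipschitz constant at most $L=L_0h/(\delta T)<1$. Since $\dot x$ has zero mean, the usual argument (cf. \cite{yorke}) gives
$$
\max|\dot x|\le\lambda\max|\ddot x|\le L\max|\dot x|,
$$
so $x$ is constant. Thus $q$ and $y$ are constant, and then $\dot p=-hu(y)\partial_q\varphi(q)$ is constant as well. As $p$ is a closed curve in $\R^n$, the trajectory is constant.

\smallskip

\textit{Conclusion.} By Lemma \ref{slow} and (\ref{compar}), $c(H)\ge h-a-\eta$. Letting $\eta\to0$ and increasing $h$, we get
$$
c(H)\ge\min\{b,\kappa_0\delta T-a\}.
$$
Now let $W_0\ge0$ be a smooth function on $\T$ that vanishes only at $y_0$. The functions $-CW_0(y)$ are slow, with maximum $0$. By the third hypothesis, given $\eta>0$ we have $-CW_0(y)\le-H+\eta$ for large $C$. Hence $c(-H)\ge0$, and the last property in Remark \ref{selector} finishes the proof.
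\end{proof}

\subsection{The distance to the identity}

The two estimates match, and this gives the main result of the section.

\begin{teo}\label{formula}
There is an absolute constant $\kappa_1>0$ such that, for every affine flow $(N,V)$ and every smooth $f\ge0$ on $N$, the Hamiltonian $H=f(q)\sin2\pi y$ satisfies
$$
\kappa_1\Psi(f)\le\di(1,e^H)\le3\,\Psi(f).
$$
In particular $\ell_H(t)\asymp\sup_{\eps>0}\min\{t\eps,\tau_f(\eps)\}$.
\end{teo}
\begin{proof}
Let $\eps>0$ and $0<T<\tau_f(\eps)$. We apply Proposition \ref{lower} to a segment of duration $T$ contained in $\{f\ge\eps\}$, with $J=[1/12,5/12]$, $a=0$, $b=\eps/2$ and $y_0=0$. We obtain $\di(1,e^H)\ge\min\{\eps/2,\kappa_0T/3\}$. This proves the first inequality, with $\kappa_1=\min\{1/2,\kappa_0/3\}$.

Now let $h>\Psi(f)$. Then $\tau_f(h)<h$, so Lemma \ref{clock} provides $S$ with $0\le S\le h$ and $VS=1$ on $Z=\{f\ge h\}$. The map $\psi=e^{-S/2}$ fixes $q$, adds $1/2$ to $y$ over $Z$, and satisfies $\di(1,\psi)\le h/2$. Let $\hat f$ be as in Remark \ref{trunc}, and put $\hat H=\hat f(q)\sin2\pi y$. Since $\hat f$ vanishes outside $Z$, we have $\hat H\circ\psi=-\hat H$. By Lemma \ref{basic},
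$$
\di(1,e^H)\le\di(1,e^{\hat H})+\osc(H-\hat H)\le h+2(h+\eta).
$$
Letting $\eta\to0$ and $h\to\Psi(f)$ gives the second inequality. The last assertion follows by applying the estimate to $tf$.
\end{proof}

\section{Prescribed growth}\label{growth}

Smoothness limits the ways in which a function $f\ge0$ can vanish, so Theorem \ref{formula} by itself is not enough to prescribe the growth. We gain freedom by using the functions $f-\eps$. Their derivatives do not depend on $\eps$, while the flows they produce stop growing at a distance that does. We will place infinitely many of them in disjoint slabs.

\begin{defi}[Slabs]\label{slabs}
For $j\ge0$ let $\delta_j=\frac1{20}(j+1)^{-2}$. Since $4\sum\delta_j<1/2$, we can choose points $y_j$ such that the intervals $I_j=[y_j-\delta_j,y_j+3\delta_j]$ are pairwise disjoint and contained in $(0,1/2)$. Fix a smooth $U_1:\R\to[0,1]$, supported in $(0,1)$ and equal to $1$ on $[1/3,2/3]$. Let $u_j$ be the function on $\T$ that equals $U_1((y-y_j)/\delta_j)$ on $I_j$ and is zero elsewhere. Given $f_j\in C^\infty(N)$, we consider
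\begin{equation}\label{suma}
H=\sum_{j\ge0}f_j(q)\,\big(u_j(y)-u_j(y-\delta_j)\big).
\end{equation}
The derivatives of $u_j$ of any fixed order grow polynomially in $j$. So the series converges in $C^\infty(M)$ if each $C^r$ norm of $f_j$ decays exponentially in $j$.
\end{defi}

The slabs can be treated simultaneously, so that their costs do not add up.

\begin{lem}\label{upper}
Assume that (\ref{suma}) converges in $C^\infty(M)$, and let $h>0$. If for each $j$ the set $Z_j=\{|f_j|\ge h\}$ contains no segment of duration $h/\delta_j$, then $\di(1,e^H)\le4h$.
\end{lem}
\begin{proof}
By Lemma \ref{basic}.1 we can assume that the sum is finite. Take $\hat f_j$ as in Remark \ref{trunc}, and put
$$
F=\sum\hat f_j(q)\,u_j(y),\qquad F'=\sum\hat f_j(q)\,u_j(y-\delta_j).
$$
All the summands have disjoint supports. Hence $\osc(H-F+F')\le2(h+\eta)$ and $e^{F-F'}=e^Fe^{-F'}$.

By Lemma \ref{clock} there are functions $S_j$ with $0\le S_j\le h/\delta_j$ and $VS_j=1$ on $Z_j$. Let $\zeta_j:\T\to[0,1]$ be smooth, supported in $I_j$ and equal to $1$ on a neighbourhood of $[y_j,y_j+2\delta_j]$. Put
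$$
G=-\sum\delta_j\,S_j(q)\,\zeta_j(y),\qquad\psi=e^G.
$$
Since $-h\le G\le0$, we have $\di(1,\psi)\le h$. By (\ref{motion}), the flow of $G$ satisfies $\dot q=0$ and $\dot y=\delta_j$ on the set $\{q\in Z_j,\ y_j\le y\le y_j+2\delta_j\}$. Therefore $\psi$ maps
$$
\{q\in Z_j,\ y_j\le y\le y_j+\delta_j\}\quad\textrm{onto}\quad\{q\in Z_j,\ y_j+\delta_j\le y\le y_j+2\delta_j\},
$$
fixing $q$ and adding $\delta_j$ to $y$. The function $F$ vanishes outside the sets on the left, and $F'$ vanishes outside the sets on the right, so $F'=F\circ\psi^{-1}$. It follows that $e^{F-F'}=e^F\psi e^{-F}\psi^{-1}$. By Lemma \ref{basic} we get $\di(1,e^H)\le2h+2(h+\eta)$, and $\eta>0$ is arbitrary.
\end{proof}

\begin{defi}[Functions of exponent $\nu$]\label{exponent}
A smooth function $f\ge0$ on $N$ has \textit{exponent} $\nu>0$ if there are constants $A\ge1$ and $0<\eps_0\le1$ such that
\begin{enumerate}
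\item $A^{-1}\eps^{-\nu}\le\tau_f(\eps)\le A\eps^{-\nu}$ for $0<\eps\le\eps_0$,
\item every segment of duration $1$ meets $\{f>\eps_0\}$.
\end{enumerate}
Since $\tau_f$ is nonincreasing and vanishes for $\eps>\max f$, we can enlarge $A$ so that $\tau_f(\eps)\le A\eps^{-\nu}$ holds for all $\eps>0$. We will always do so.
\end{defi}

\begin{teo}[Prescribed growth]\label{prescribed}
Assume that the affine flow $(N,V)$ carries a function of exponent $\nu$, and let $0<\beta<\theta=\nu/(1+\nu)$. Then there is a constant $C$ with the following property. For every nondecreasing $g:[1,+\infty)\to[1,+\infty)$ such that $g(t)/t^\beta$ is nonincreasing, there exists $H\in C^\infty(M)$ with
$$
\tfrac12\,g(t)\le\di(1,e^{tH})\le C\,g(t)\qquad\textrm{for all }t\ge1.
$$
\end{teo}
\begin{proof}
Let $f,A,\eps_0$ be as in Definition \ref{exponent}. Fix $D\ge1$ such that $2D^{-1/\nu}\le\eps_0$ and $\kappa_0D\ge12\cdot2^\nu A$. For $j\ge0$ put $t_j=2^j$ and $g_j=g(t_j)$, and define $\eps_j$ and $s_j$ by
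\begin{equation}\label{params}
\delta_j\,\eps_j^{-\nu}=D\,g_j,\qquad t_j\,s_j\,\eps_j=g_j.
\end{equation}
Note that $2\eps_j\le\eps_0$. We define $H$ by (\ref{suma}), with
$$
f_j=s_j\,(f-\eps_j).
$$
Since $g_j\le g(1)\,t_j^\beta$, we have
$$
s_j=(D/\delta_j)^{1/\nu}\,g_j^{1/\theta}\,t_j^{-1}=O\big((j+1)^{2/\nu}\,2^{-j(1-\beta/\theta)}\big).
$$
This decays exponentially, so $H$ is smooth. Now fix $t\ge1$.

\smallskip

\textit{The lower bound.} Let $j$ be such that $t_j\le t<2t_j$. Let $J$ be the middle third of $[y_j,y_j+\delta_j]$, and put $a=ts_j\eps_j$, so that $g_j\le a<2g_j$. On $\{y\in J\}$ we have
$$
tH=ts_j(f-\eps_j)\ge-a,
$$
and there $tH\ge a$ wherever $f\ge2\eps_j$. The set $\{f\ge2\eps_j\}$ contains a segment of duration $T=A^{-1}(2\eps_j)^{-\nu}$, and by (\ref{params})
$$
\kappa_0\,\frac{\delta_j}3\,T=\frac{\kappa_0Dg_j}{3\cdot2^\nu A}\ge4g_j>2a.
$$
Also $H=0$ on $\{y=0\}$. Proposition \ref{lower}, with $b=a$, gives $\di(1,e^{tH})\ge a\ge g_j\ge g(t)/2$.

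\smallskip

\textit{The upper bound.} Put $h=2AD\,g(t)$. We check the hypothesis of Lemma \ref{upper} for the functions $tf_j$. Let $\Sigma$ be a segment of duration $T$ contained in $\{|tf_j|\ge h\}$. We must show that $\delta_jT<h$.

Assume first that $t_j\le t$. The function $f-\eps_j$ does not vanish on $\Sigma$, so it has constant sign there. If it is negative, then $T<1$ by the second condition of Definition \ref{exponent}. If it is positive, then $T\le\tau_f(\eps_j)$. In both cases $T\le A\eps_j^{-\nu}$, so $\delta_jT\le ADg_j<h$.

Assume now that $r=t/t_j<1$, and put $\eps=\eps_jr^{\theta-1}>\eps_j$. Since $g(t)/t^\beta$ is nonincreasing,
$$
ts_j\eps=g_jr^\theta\le g_jr^\beta\le g(t)<h.
$$
Hence $|f-\eps_j|\ge\eps$ on $\Sigma$. As $f\ge0$ and $\eps>\eps_j$, this forces $f\ge\eps$ on $\Sigma$. Using $\nu(1-\theta)=\theta$, we obtain
$$
\delta_jT\le\delta_jA\eps^{-\nu}=AD\,g_jr^\theta\le AD\,g(t)<h.
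$$
Lemma \ref{upper} now gives $\di(1,e^{tH})\le4h=8AD\,g(t)$.
\end{proof}

\section{Applications and examples}\label{examples}

It remains to estimate sojourn times for concrete affine flows. In Section \ref{general} we leave that setting and treat manifolds that need not be aspherical.

\subsection{The product of two tori}\label{cuatro}

Take $\Gamma=\Z\times\alpha\Z$ and $v=(1,1)$. After dividing the coordinate $q_2$ by $\alpha$, we have $N=\T^2$ with the linear flow of velocity $(1,1/\alpha)$. The associated manifold is $M=(\T^4,\omega_\alpha)$, and $y=p_1+p_2$. Recall that $\alpha$ is \textit{badly approximable} if $|\alpha-a/b|\ge\kappa/b^2$ for some $\kappa>0$ and all fractions $a/b$. Quadratic irrationals have this property, and it passes from $\alpha$ to $1/\alpha$.

\begin{lem}\label{sojourn}
Let $d(q)$ be the flat distance from $q\in\T^2$ to the origin. There is $\kappa>0$ such that $\tau_d(r)\ge\kappa/r$ for all small $r$. If $\alpha$ is badly approximable, then $\tau_d(r)\asymp1/r$ for small $r$.
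\end{lem}
\begin{proof}
Consider the points $q$ such that the segment of duration $T$ starting at $q$ meets $\{d<r\}$. They form a set of area at most $\pi r^2+2rT\sqrt{1+\alpha^{-2}}$. This is less than $1$ if $r$ and $rT$ are small, which proves the first claim.

Let $\alpha$ be badly approximable and let $k\ge1$ be an integer. A segment of duration $k$ meets the circle $\{q_1=0\}$ at points with $q_2=x+i/\alpha$, for some $x$ and all $0\le i<k$. By Dirichlet's theorem there are coprime integers $a,b$ with $1\le b\le k$ and $|1/\alpha-a/b|\le1/(bk)$. The hypothesis on $\alpha$ gives $b\ge\kappa'k$, with $\kappa'>0$ independent of $k$. For $i<b$, the point $x+i/\alpha$ is within $1/k$ of $x+ia/b$, and the latter points run through $x+\frac1b\Z$ modulo $1$. So the segment contains a point with $d\le1/b+1/k\le(1+1/\kappa')/k$. Therefore $\tau_d(r)=O(1/r)$.
\end{proof}

\begin{teo}\label{toro}
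On $(\T^4,\omega_\alpha)$, let $H=(2-\cos2\pi q_1-\cos2\pi q_2)\sin2\pi(p_1+p_2)$.
\begin{enumerate}
\item If $\alpha$ is rational, then $\ell_H(t)\asymp t$.
\item If $\alpha$ is irrational, then $\ell_H(t)=o(t)$, while $\ell_H(t)\ge\kappa\,t^{1/3}$ for some $\kappa>0$ and all $t\ge1$. In particular $e^{tH}$ has intermediate growth.
\item If $\alpha$ is badly approximable, for instance $\alpha=\sqrt2$, then $\ell_H(t)\asymp t^{1/3}$.
\end{enumerate}
\end{teo}
\begin{proof}
Let $f=2-\cos2\pi q_1-\cos2\pi q_2$, so that $8d^2\le f\le2\pi^2d^2$. By Theorem \ref{formula} we have $\ell_H(t)\asymp\Psi(tf)$, and this quantity is positive and nondecreasing in $t$.

If $\alpha$ is rational, some closed orbit misses the origin. Then $\tau_f(\eps)=+\infty$ for small $\eps$, and the first item follows from (\ref{minmax}). If $\alpha$ is irrational, the flow is minimal and $\Psi(tf)=o(t)$ by Remark \ref{psi}. By Lemma \ref{sojourn}, for small $\eps$ the time $\tau_f(\eps)$ is bounded below by a positive multiple of $\eps^{-1/2}$. When $\alpha$ is badly approximable it is also bounded above by such a multiple. The remaining assertions follow by taking $\eps=t^{-2/3}$ in (\ref{minmax}).
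\end{proof}

\begin{rem}\label{medio}
For badly approximable $\alpha$, the function $f$ in this proof has exponent $1/2$. The second condition of Definition \ref{exponent} holds because every segment of duration $1$ meets $\{q_1=1/2\}$, where $f\ge2$.
\end{rem}

\paragraph{Continuous Hamiltonians} By Lemma \ref{basic}.1, each continuous function $H$ generates a one-parameter group $e^{tH}$ in the metric completion of $\Ham(M,\omega)$; these groups are also studied in \cite{bfps}. The function $\max_{s\le t}\ell_H(s)$ is nondecreasing and subadditive, so it is within a factor $2$ of a concave function. In the completion this is the only restriction on intermediate growth, already on one torus.

\begin{coro}
Let $\alpha$ be badly approximable. Let $g:[0,+\infty)\to[0,+\infty)$ be continuous, concave and unbounded, with $g(0)=0$ and $g(t)=o(t)$. Then there is a continuous function $H$ on $(\T^4,\omega_\alpha)$ with $\ell_H\asymp g$.
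\end{coro}
\begin{proof}
The functional $\Psi$ is $1$-Lipschitz for the uniform norm, so Theorem \ref{formula} extends to continuous $f\ge0$. The function $g$ is strictly increasing and $g(t)/t$ decreases to $0$. Hence there is a continuous nondecreasing function $\varphi$ on $[0,+\infty)$ with $\varphi(0)=0$ and $\varphi(1/g(t))=g(t)/t$ for $t\ge1$. Let $f=\varphi\circ d$ and $r=1/g(t)$. We have $\tau_f(\varphi(r))\ge\tau_d(r)$, and $\tau_f(\eps)\le\tau_d(r)$ for $\eps>\varphi(r)$. So $\Psi(tf)$ lies between the numbers $t\varphi(r)=g(t)$ and $\tau_d(r)$. By Lemma \ref{sojourn}, $\Psi(tf)\asymp g(t)$.
\end{proof}

\subsection{Flows along the moment curve}

To reach all exponents we need an affine flow in which one coordinate moves extremely slowly. Fix $m\ge1$, and identify $\Z^{m+1}\subset\R^{m+1}$ with the rings of truncated polynomials $\Z[x]/(x^{m+1})\subset\R[x]/(x^{m+1})$. Let $\sigma$ be the ring automorphism given by $\sigma(x)=x(1-x)^{-1}$. Its matrix is integral and unipotent. Let $\Gamma$ be the group of affine maps of $\R^{m+1}\times\R$ generated by
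$$
(w,z)\mapsto(w+(1-zx)k,\ z)\quad(k\in\Z^{m+1}),\qquad\qquad(w,z)\mapsto(\sigma(w),\ z+1).
$$
Their linear parts belong to $\mathrm{GL}_{m+2}(\Z)$ and fix $v=(1,0)$, where $1$ is the unit of the ring. We now pass to the coordinates $(\xi,z)$, with $\xi=(1-zx)^{-1}w$. Since
$$
\sigma(1-zx)=(1-(z+1)x)(1-x)^{-1},
$$
the generators become
$$
(\xi,z)\mapsto(\xi+k,\ z),\qquad\qquad(\xi,z)\mapsto(P\xi,\ z+1),\quad P\xi=(1-x)^{-1}\sigma(\xi).
$$
Here $P\in\mathrm{GL}_{m+1}(\Z)$. Thus $\Gamma$ satisfies the requirements of Definition \ref{aflow}, and its quotient $N_m$ is the mapping torus of the automorphism $P$ of $\T^{m+1}$. The flow fixes $z$ and moves $\xi=(\xi_0,\dots,\xi_m)$ with velocity
$$
(1-zx)^{-1}=(1,z,z^2,\dots,z^m).
$$
The coordinate $\xi_0\in\T$ is preserved by $P$, so it is defined on all of $N_m$. We denote by $M_m$ the associated symplectic manifold, which has dimension $2m+4$.

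\begin{lem}\label{moment}
The affine flow $N_m$ carries a function of exponent $m/2$.
\end{lem}
\begin{proof}
Let $\chi$ be a smooth function supported in $[-1/4,1/4]$, with $0\le\chi(z)\le z^2$ and with $\chi(z)=z^2$ for $|z|\le1/8$. Let $b:\T\to[0,1]$ be smooth, equal to $1$ on $[1/8,3/8]$ and to $0$ on $[1/2,1]$. On the fundamental domain $|z|\le1/2$ put
$$
f=\sin^2(\pi\xi_0)+\chi(z)\,b(\xi_m).
$$
This defines a smooth function on $N_m$. Every segment of duration $1$ meets $\{\xi_0=1/2\}$, where $f\ge1$.

Let $\eps\le1/64$. On the level $z=\sqrt\eps$, the coordinate $\xi_m$ needs time $\frac14\eps^{-m/2}$ to cross $[1/8,3/8]$, and meanwhile $f\ge\eps$. Hence $\tau_f(\eps)\ge\frac14\eps^{-m/2}$.

Conversely, consider a segment of duration $T\ge1$ contained in $\{f\ge\eps\}$. There are at least $\lfloor T\rfloor$ instants, one unit apart, at which $\xi_0=0$. At these instants $\chi(z)b(\xi_m)\ge\eps$. So $\sqrt\eps\le|z|\le1/4$, and the corresponding values of $\xi_m$ lie in $(0,1/2)$ modulo $1$. They form a progression of step $z^m$, which is too small to jump over $[1/2,1]$. Therefore $(\lfloor T\rfloor-1)|z|^m<1/2$, and $T\le2+\frac12\eps^{-m/2}$.
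\end{proof}

\begin{teo}\label{todas}
Let $0<\beta<1$, and choose $m$ with $\beta<m/(m+2)$. For every nondecreasing $g:[1,+\infty)\to[1,+\infty)$ with $g(t)/t^\beta$ nonincreasing, there is $H\in C^\infty(M_m)$ such that $\ell_H\asymp g$. If $\beta<1/3$, the same holds on $(\T^4,\omega_\alpha)$ for every badly approximable $\alpha$.
\end{teo}
\begin{proof}
Combine Theorem \ref{prescribed} with Lemma \ref{moment} and Remark \ref{medio}.
\end{proof}

\begin{rem}
The symplectic class of $M_m$ is rational, so intermediate growth does not require irrational periods. Indeed, the deck transformations of $\R^{2m+4}\to M_m$ are affine maps that preserve the integer lattice. Hence every integral $2$-cycle is homologous to a sum of straight triangles with integer vertices, and these have half-integer symplectic area.
\end{rem}

\subsection{Almost linear growth}

We will use Khintchine's theorem on singular vectors (\cite{khin}, see \cite[Chapter V]{cassels}). It states that for every positive decreasing function $\psi$ there is a vector $w\in\R^3$, with rationally independent coordinates, that has the following property. For all large $K$ there exists $k\in\Z^3$ with $0<|k|\le K$ and $|\langle k,w\rangle|\le\psi(K)$.

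\begin{teo}\label{casilineal}
Let $g(t)=o(t)$. Then there are a linear symplectic form on $\T^6$ and a trigonometric polynomial $H$ such that $\ell_H(t)=o(t)$ and $\ell_H(t)\ge g(t)$ for all large $t$.
\end{teo}
\begin{proof}
Choose an increasing sequence $t_K\to+\infty$ such that $g(t)\le\kappa_1t/(2K^2)$ for $t\ge t_K$. Let $w$ be given by Khintchine's theorem for a function with $\psi(K)=1/(4t_{K+1})$ at the positive integers $K$. Consider the linear flow of velocity $w$ on $N=\T^3$ (Remark \ref{linear}), and let
$$
f=\sum_{i=1}^3(1-\cos2\pi q_i),\qquad H=f(q)\sin2\pi y.
$$
The flow is minimal and $f(0)=0$. So $\ell_H(t)=o(t)$, by Theorem \ref{formula} and Remark \ref{psi}.

Let $K$ be a large integer, and let $k$ be the corresponding integer vector. Along a segment of duration $t_{K+1}$ that starts at a point with $\langle k,q\rangle=1/2$, we have $\langle k,q\rangle\in[1/4,3/4]$. This segment stays at distance at least $1/(4K)$ from the origin of $\T^3$, so $f\ge1/(2K^2)$ on it. For $t_K\le t\le t_{K+1}$, Theorem \ref{formula} and (\ref{minmax}) give
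$$
\ell_H(t)\ge\kappa_1\min\Big\{\frac t{2K^2},\ t_{K+1}\Big\}=\frac{\kappa_1t}{2K^2}\ge g(t).\qedhere
$$
\end{proof}

Together with Proposition \ref{gap}, this shows that each closed symplectic manifold has a gap below linear growth, and that no single gap is common to all of them.

\subsection{General closed manifolds}\label{general}

If we only ask for intermediate growth, with no control of the rate, then no assumption on $\pi_2(M)$ is needed. The lower bound now comes from the sharp energy-capacity inequality of Usher \cite{usher1}, which holds on every closed symplectic manifold. We use it in the following form. Let $K\ge0$ be a smooth function that attains its maximum on a nonempty open set and has no nonconstant periodic orbit of period at most $1$. If $\phi\in\Ham(M,\omega)$ displaces the support of $K$, then $\di(1,\phi)\ge\max K$.

\begin{teo}\label{criterio}
Let $(M,\omega)$ be a closed symplectic manifold, $\Omega\subset M$ a nonempty open set, and $y:\Omega\to I$ a proper smooth map to an open interval. Assume that there are smooth maps $x_j:\Omega\to\T$ such that the brackets $\{x_j,y\}=c_j$ are nonzero constants tending to $0$. Then $\Ham(M,\omega)$ has a one-parameter group of intermediate growth.
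\end{teo}
\begin{proof}
Changing signs, we can assume that $c_j>0$. The map $\pi_j=(x_j,y):\Omega\to\T\times I$ is a proper submersion, hence it is onto. If $F$ has compact support in $\T\times I$, then $F\circ\pi_j$ extends by zero to $M$. Its flow projects to the Hamiltonian flow of $F$ for the area form $c_j^{-1}dx\wedge dy$.

Choose pairwise disjoint open intervals $I_j\subset I$. After replacing $(x_j)$ by a subsequence, the area of $\T\times I_j$ for the $j$-th form tends to infinity. Then $\T\times I_j$ contains a symplectically embedded copy of the standard disc $\{a^2+b^2<25r_j^2\}$, with $r_j\to+\infty$. In this disc let $F_j=a\,\zeta_j$, where $\zeta_j$ is a radial function, equal to $1$ up to radius $3r_j$ and to $0$ beyond radius $4r_j$. Put $H_j=F_j\circ\pi_j$, and let
$$
H=\sum_js_jH_j,
$$
with $s_j>0$ so small that the series converges absolutely in every $C^r$ norm. The summands are supported in the disjoint sets $\{y\in I_j\}$, so their flows commute.

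There is a radial function, compactly supported in the disc, whose time-one map is the half turn up to radius $4r_j$. Its composition with $\pi_j$ generates a map $\psi_j\in\Ham(M,\omega)$ with $H_j\circ\psi_j=-H_j$. By Lemma \ref{basic}, for every $l$ we have
$$
\ell_H(t)\le2\sum_{j\le l}\di(1,\psi_j)+t\sum_{j>l}s_j\osc H_j.
$$
Dividing by $t$, letting $t\to+\infty$ and then $l\to+\infty$, we obtain $\rho(H)=0$.

Up to radius $3r_j$, the flow of $F_j$ is a translation with unit speed. So at time $2r_j$ it displaces the open disc $B_j$ of radius $r_j$ centred at the origin, and $e^{tH}$ displaces $\pi_j^{-1}(B_j)$ at time $t=2r_j/s_j$. Let $k\ge0$ be a smooth nonincreasing function supported in $[0,\pi r_j^2)$, equal to $\pi r_j^2/2$ near $0$, and with $|k'|<1$. Let $K$ be the composition of $k(\pi(a^2+b^2))$ with $\pi_j$. A nonconstant orbit of $K$ projects to a circle that is traversed in time $1/|k'|>1$. The energy-capacity inequality therefore gives
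$$
\ell_H(2r_j/s_j)\ge\pi r_j^2/2,
$$
and $\ell_H$ is unbounded.
\end{proof}

\begin{coro}\label{k3}
One-parameter groups of intermediate growth exist on the following manifolds.
\begin{enumerate}
\item Every torus $\T^{2n}$ with a linear symplectic form that is not a multiple of a rational one.
\item The K3 surface, with a suitable symplectic form. This example is simply connected.
\item The product of any of these with an arbitrary closed symplectic manifold.
\end{enumerate}
\end{coro}
\begin{proof}
For $k\in\Z^{2n}$, the map $\langle k,\cdot\rangle:\T^{2n}\to\T$ has a constant Hamiltonian field $\Pi k$, where the invertible matrix $\Pi$ is not a multiple of a rational matrix. We claim that some $\Pi k$ is not a multiple of a rational vector. Otherwise we could write $\Pi e_i=\lambda_iw_i$, with $w_1,\dots,w_{2n}$ a rational basis. Looking at $\Pi(e_i+e_j)$, we would find that all the ratios $\lambda_i/\lambda_j$ are rational, a contradiction. For $k$ as in the claim, the numbers $\langle l,\Pi k\rangle$ with $l\in\Z^{2n}$ are dense in $\R$. So Theorem \ref{criterio} applies to $y=\langle k,\cdot\rangle$, restricted to the preimage of an open arc, and to suitable maps $x_j=\langle l_j,\cdot\rangle$.

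For the second item, take $(\T^4,\omega_\alpha)$ with $\alpha$ irrational, and let $y=p_1+p_2$ and $\Omega=\{1/8<y<3/8\}$. The brackets $\{l_1q_1+l_2q_2,y\}=l_1+l_2/\alpha$ are dense in $\R$. The closure of $\Omega$ is disjoint from its image under the involution $-1$, so it embeds in the smooth part of $\T^4/\pm1$. The Kummer resolution of this quotient is a K3 surface. It carries a symplectic form that agrees with $\omega_\alpha$ outside an arbitrarily small neighbourhood of the sixteen exceptional spheres. Hence it contains a symplectic copy of $\Omega$, and Theorem \ref{criterio} applies.

Finally, the hypothesis of Theorem \ref{criterio} is inherited by products with closed symplectic manifolds.
\end{proof}

\medskip

$\S$ Our constructions leave two natural questions open. Does the dichotomy between bounded and linear growth hold on the standard torus $\T^{2n}$, $n\ge2$, or on $\mathbb CP^n$, $n\ge 2$? Is a rate such as $t/\log t$, which lies just outside Theorem \ref{todas}, the growth of a smooth autonomous flow on some closed manifold?

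\begin{thebibliography}{XX}

\bibitem{bp} M. Bialy, L. Polterovich: Geodesics of Hofer's metric on the group of Hamiltonian diffeomorphisms. Duke Math. J. 76 (1994), no. 1, 273--292.

\bibitem{bfps} L. Buhovsky, B. Feuerstein, L. Polterovich, E. Shelukhin: A dichotomy for the Hofer growth of area preserving maps on the sphere via symmetrization. arXiv:2408.08854.

\bibitem{cassels} J. W. S. Cassels: An introduction to Diophantine approximation. Cambridge University Press, 1957.

\bibitem{fgs} U. Frauenfelder, V. Ginzburg, F. Schlenk: Energy capacity inequalities via an action selector. In: Geometry, spectral theory, groups, and dynamics. Contemp. Math. 387 (2005), 129--152.

\bibitem{guth} L. Guth: Symplectic embeddings of polydisks. Invent. Math. 172 (2008), no. 3, 477--489.

\bibitem{hofer} H. Hofer: On the topological properties of symplectic maps. Proc. Roy. Soc. Edinburgh Sect. A 115 (1990), 25--38.

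\bibitem{khin} A. Khintchine: \"Uber eine Klasse linearer diophantischer Approximationen. Rend. Circ. Mat. Palermo 50 (1926), 170--195.

\bibitem{lm} F. Lalonde, D. McDuff: The geometry of symplectic energy. Ann. of Math. (2) 141 (1995), no. 2, 349--371.

\bibitem{lar} G. Larotonda: The metric geometry of infinite dimensional Lie groups and their homogeneous spaces. arXiv:1805.02631.

\bibitem{mcduff} D. McDuff: Geometric variants of the Hofer norm. J. Symplectic Geom. 1 (2002), no. 2, 197--252.

\bibitem{milnor} J. Milnor: Curvatures of left invariant metrics on Lie groups. Advances in Math. 21 (1976), no. 3, 293--329.

\bibitem{polbook} L. Polterovich: The geometry of the group of symplectic diffeomorphisms. Lectures in Mathematics ETH Z\"urich. Birkh\"auser, Basel, 2001.

\bibitem{pr} L. Polterovich, D. Rosen: Function theory on symplectic manifolds. CRM Monograph Series, 34. American Mathematical Society, Providence, RI, 2014.

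\bibitem{ps} L. Polterovich, K. F. Siburg: On the asymptotic geometry of area-preserving maps. Math. Res. Lett. 7 (2000), 233--243.

\bibitem{schwarz} M. Schwarz: On the action spectrum for closed symplectically aspherical manifolds. Pacific J. Math. 193 (2000), no. 2, 419--461.

\bibitem{sikorav} J.-C. Sikorav: Syst\`emes hamiltoniens et topologie symplectique. Dipartimento di Matematica dell'Universit\`a di Pisa, 1990.

\bibitem{usher1} M. Usher: The sharp energy-capacity inequality. Commun. Contemp. Math. 12 (2010), no. 3, 457--473.

\bibitem{usher2} M. Usher: Many closed symplectic manifolds with infinite Hofer-Zehnder capacity. Trans. Amer. Math. Soc. 364 (2012), no. 11, 5913--5943.

\bibitem{yorke} J. A. Yorke: Periods of periodic solutions and the Lipschitz constant. Proc. Amer. Math. Soc. 22 (1969), 509--512.

\bibitem{zehnder} E. Zehnder: Remarks on periodic solutions on hypersurfaces. In: Periodic solutions of Hamiltonian systems and related topics. Reidel, Dordrecht, 1987, 267--279.

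\end{thebibliography}
\end{document}
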